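\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\VF{\mathrm{VF}}\def\RV{\mathrm{RV}}\def\rv{\operatorname{rv}}
\def\val{\operatorname{val}}\def\Vol{\operatorname{Vol}}
\def\Spec{\operatorname{Spec}}\def\Var{\mathrm{Var}}
\def\m{\mathfrak m}\def\n{\mathfrak n}\def\kk{\mathbf k}
\def\x{\mathbf x}\def\y{\mathbf y}
\def\LL{\mathbb L}\def\UU{\mathbb U}\def\OO{\mathcal O}\def\RR{\mathcal R}
\def\Sc{\mathscr S}\def\KG{K_0^G(\Var_k)}

\title{The motivic Thom--Sebastiani theorem with wild monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the motivic Thom--Sebastiani formula over a perfect field $k$ of any characteristic. It holds in a Grothendieck ring of varieties with an action of the full Galois group of $k((t))$, in which nothing is inverted. It applies to regular functions on arbitrary varieties, to all formal functions in characteristic zero, and to algebraizable formal functions in positive characteristic, including all those with an isolated critical point. In positive characteristic no resolution of singularities is used.
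\end{abstract}
\maketitle

\section{Introduction}
For holomorphic germs $f$ and $g$ with isolated critical points, put $(f\oplus g)(x,y)=f(x)+g(y)$. Sebastiani and Thom \cite{ST} showed that the vanishing cohomology of $f\oplus g$, with its monodromy, is the tensor product of those of $f$ and $g$. Deligne saw that an algebraic version requires a local convolution product. This product was studied by Laumon \cite{Lau}, and the $\ell$-adic formula in positive characteristic, where the monodromy can be wild, was proved by Fu \cite{Fu} and Illusie \cite{Il}. In characteristic zero the formula was lifted to Grothendieck rings by Denef--Loeser \cite{DL} and Looijenga \cite{Lo}. It was extended there by Guibert--Loeser--Merle \cite{GLM} and Fichou--Yin \cite{FY}, and lifted to motivic sheaves by Descombes--Scholbach \cite{DS}.

The theory of Kontsevich and Soibelman \cite{KS} needs the motivic formula for formal functions. L\^e \cite{Le} proved it over an algebraically closed field of characteristic zero, after inverting the class $\LL$ of the affine line and all the elements $1-\LL^i$. We remove the localization and allow any perfect field. In positive characteristic the usual expression for the motivic Milnor fiber does not satisfy the formula (Remark \ref{fail}). Both the Milnor fiber $\Sc_f$ and the convolution $*$ have to record wild ramification. With suitable definitions we prove
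$$1-\Sc_{f\oplus g}=(1-\Sc_f)*(1-\Sc_g).$$
One restriction remains: in positive characteristic, a formal function must become algebraic after a change of coordinates. This is automatic if the critical point is isolated. We do not treat the other formal functions in positive characteristic.

Like L\^e, we follow Hrushovski--Loeser \cite{HL} and regard $\Sc_f$ as a volume of the analytic Milnor fiber. In characteristic zero, a volume with values in the unlocalized ring comes from the work of Hrushovski--Kazhdan \cite{HK}; see Nicaise--Payne \cite{NP} and Nicaise--Shinder \cite{NS}. We need it in every characteristic, with its Galois action and a Fubini theorem, so we give a construction. The idea of contracting open balls one variable at a time, and of reducing Fubini's theorem to two variables, is from \cite{HK}. We replace the decompositions used there by the stable reduction of Galois covers of curves, in the manner of de Jong \cite{dJ}.

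Section \ref{prelim} fixes the Grothendieck ring and recalls L\^e's theorem. Section \ref{statements} states the results, Theorems \ref{regular} and \ref{formal}. The volume is constructed in Section \ref{volume}. Regular functions are treated in Section \ref{secreg}, and formal functions in Section \ref{secformal}.

\section{Preliminaries}\label{prelim}
Throughout, $k$ is a perfect field of characteristic exponent $p$, and $G$ is the absolute Galois group of $k((t))$. We give $K=k(t)$ the $t$-adic valuation. An algebraic closure of a field $F$ is written $F^a$.

\subsection{Grothendieck rings of varieties with Galois action}
A \emph{$G$-variety} is given by a finite Galois extension $L/k((t))$, with group $N$ and residue field $k'$, and a quasi-projective $k'$-variety $X$ with an action of $N$ compatible with the action on $k'$. It is identified with the $G$-varieties obtained by enlarging $L$. For algebraically closed $k$, this is just a variety on which a finite quotient of $G$ acts. The ring $\KG$ is generated by the classes of $G$-varieties, with the following relations:
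\begin{itemize}
\item $[X]=[Y]+[X\setminus Y]$ if $Y$ is closed and stable;
\item $[X]=[Y]$ if there is an equivariant universal homeomorphism $X\to Y$;
\item $[X\times\mathbb A^1]=\LL[X]$ for every fiberwise affine lift of the action on $X$.
\end{itemize}
The second relation is the usual one for wild quotients, cf.\ \cite{Ha}.

For $m$ prime to $p$, a quasi-projective $k$-variety $X$ with a $\mu_m$-action gives a $G$-variety. Here $L=k'((u))$ with $u^m=t$, and our convention is that $(\zeta u,x)$ and $(u,\zeta x)$ lie in the same $N$-orbit. In characteristic zero all $G$-varieties arise in this way, and the second relation follows from the first. Moreover, affine $\mu_m$-actions on $X\times\mathbb A^n$ are piecewise diagonalizable. So in that case $\KG$ is the usual ring $K_0^{\hat\mu}(\Var_k)$.

\subsection{The motivic Milnor fiber in characteristic zero}
Let $f\in k[[x_1,\dots,x_d]]$ be nonzero with $f(0)=0$. A \emph{resolution} of $f$ is a projective birational morphism $h:Y\to\Spec k[[x]]$, an isomorphism over $\{f\neq0\}$, such that $Y$ is regular and $\operatorname{div}(f\circ h)=\sum n_iE_i$ has strict normal crossings. Let $E_I^\circ$ be the set of points of $h^{-1}(0)$ which lie on $E_i$ exactly for $i\in I$. Near such a point $f\circ h=u\prod_{i\in I}y_i^{n_i}$ with $u$ a unit. Put $m_I=\gcd_{i\in I}n_i$. The equations $z^{m_I}=u^{-1}$ define a $\mu_{m_I}$-cover $\widetilde E_I^\circ\to E_I^\circ$. In characteristic zero, the motivic Milnor fiber of \cite{KS,Le} is
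\begin{equation}\label{res}
\Sc_f=\sum_{I\ne\emptyset}(1-\LL)^{|I|-1}[\widetilde E_I^\circ].
\end{equation}
We shall see in Section \ref{secformal} that it is independent of $h$ before any localization.

\subsection{The known formula for formal functions}
Let $\mathsf F_i^m\subset\mathbb G_m^2$ be the curve $u_1^m+u_2^m=i$, for $i=0,1$. The convolution of two $\mu_m$-varieties is
\begin{equation}\label{tame}
[X]*[Y]=-[\mathsf F_1^m\times^{\mu_m\times\mu_m}(X\times Y)]+[\mathsf F_0^m\times^{\mu_m\times\mu_m}(X\times Y)],
\end{equation}
with the diagonal action. Put $\Sc_f^\phi=(-1)^{d-1}(\Sc_f-1)$.

\begin{theorem}[L\^e \cite{Le}]\label{le}
If $k$ is algebraically closed of characteristic zero, then $\Sc^\phi_{f\oplus g}=\Sc^\phi_f*\Sc^\phi_g$ in $K_0^{\hat\mu}(\Var_k)[\LL^{-1},(1-\LL^i)^{-1}:i\geq1]$.
\end{theorem}

\begin{remark}\label{fail}
Let $p=2$ and $f=x^2+x^3$. The right side of \eqref{res} equals $1$, so the formula would predict the value $1$ for $f\oplus f$. But $f\oplus f$ defines two smooth branches with contact of order two. The exceptional curves have multiplicities $2$ and $4$, and \eqref{res} gives $\LL+(\LL-2)+3(1-\LL)=1-\LL$.
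\end{remark}

\section{The motivic Thom--Sebastiani formula in any characteristic}\label{statements}
\subsection{The motivic Milnor fiber}
In Section \ref{volume} we attach a class $\Vol(X)\in\KG$ to every semi-algebraic set $X$ over $K$. Let $\x$ be a rational point of a $k$-variety, and $f$ a regular function vanishing at $\x$. Write $]\x[$ for the \emph{tube} of $\x$, the set of points over the valuation ring which reduce to $\x$. We define
\begin{equation}\label{def}
\Sc_{f,\x}=\Vol\{z\in\,]\x[\ :\ f(z)=t\}.
\end{equation}
This agrees with \eqref{res} for a resolution in which all $m_I$ are prime to $p$ (Proposition \ref{snc}).

A formal function is \emph{algebraizable} if a formal change of coordinates turns it into an algebraic power series, that is, a regular function on an \'etale neighborhood of the origin. We then define $\Sc_f$ by \eqref{def}. If the partial derivatives of $f$ generate an ideal of finite colength, then $f$ is equivalent to a polynomial by finite determinacy, so it is algebraizable.

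\subsection{The convolution product}\label{conv}
Let $X$ and $Y$ be $G$-varieties, given with the same $L$ and $N$. Choose a Galois cover of smooth projective curves $\varphi:C\to\mathbb P^1_k$ and a point $o$ above $0$ at which the completed function field is $L$. Then $N$ is the stabilizer of $o$. Consider the smooth compactification of the $K$-curve
$$\varphi(u_1)+\varphi(u_2)=t.$$
Over a finite Galois extension of $k((t))$, choose a semistable model of it which maps to $C\times C$ and on which $G$ and $N\times N$ act. We require that the points with $u_1=o$ or $u_2=o$ have distinct smooth reductions, and that no group element exchanges the two branches at a node.

In the part of the special fiber above $o\times o$, let $\mathsf N$ be the set of nodes. Let $\mathsf F$ be the set of smooth points other than the reductions just mentioned. Put
\begin{equation}\label{wild}
[X]*[Y]=-[\mathsf F\times^{N\times N}(X\times Y)]+(\LL-1)[\mathsf N\times^{N\times N}(X\times Y)].
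\end{equation}
Here $\times^{N\times N}$ is the fiber product over $o\times o$, divided by $N\times N$, and $G$ acts through $\mathsf F$ and $\mathsf N$.

\begin{proposition}\label{product}
Formula \eqref{wild} is independent of the choices. It defines a commutative and associative product on $\KG$ with unit $1$. For $\mu_m$-varieties with $m$ prime to $p$, it agrees with \eqref{tame}.
\end{proposition}

\subsection{Statement of the results}
\begin{theorem}\label{regular}
Let $f$ and $g$ be regular functions on $k$-varieties, possibly singular, vanishing at rational points $\x$ and $\y$. Then
$$1-\Sc_{f\oplus g,(\x,\y)}=(1-\Sc_{f,\x})*(1-\Sc_{g,\y})\quad\text{in }\KG.$$
\end{theorem}

\begin{theorem}\label{formal}
Let $f\in k[[x]]$ and $g\in k[[y]]$ be nonzero and vanish at the origin. If $k$ has positive characteristic, assume that they are algebraizable. Then
$$\Sc^\phi_{f\oplus g}=\Sc^\phi_f*\Sc^\phi_g\quad\text{in }\KG.$$
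\end{theorem}

Theorem \ref{le} follows from Theorem \ref{formal} by localization.

\section{Extension of Hrushovski--Kazhdan's volume}\label{volume}
\subsection{The theory ACVF}
Let $\UU$ be a large saturated algebraically closed valued field extending $K$. Write $\VF$ for its underlying set, and $\OO$, $\m$, $\kk$, $\Gamma$ for its valuation ring, maximal ideal, residue field and value group. Let $\rv:\VF\to\RV=\VF^\times/(1+\m)\cup\{0\}$ be the projection. Definable sets may lie in imaginary sorts. Varieties are identified with their sets of $\UU$-points, and their definable subsets are the semi-algebraic sets.

A \emph{base field} is a small, nontrivially valued subfield $F\supset k$ of $\UU$. Its perfect closure defines the same sets, and we pass to it without comment. A \emph{neighborhood} of a point is an $F$-definable set containing it. By compactness, every cover of a definable set by neighborhoods has a finite subcover.

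We use quantifier elimination and the stable embeddedness of $\kk$, $\Gamma$ and $\RV$. These hold in all characteristics; see \cite{HHM} and \cite[Section 3]{HK}. They have the following consequence.
\begin{itemize}
\item[(Q)] An embedding $\iota$ of a small subfield into $\UU$ with $\rv\circ\,\iota=\rv$ extends to an automorphism of $\UU$ which fixes $\RV$ pointwise.
\end{itemize}
Indeed, $\iota$ extends with the same property to the algebraic closure, by ramification theory. It then extends by $s\mapsto s$ to any $s$ whose class in $\RV$ is new. So $\iota\cup\mathrm{id}_{\RV}$ is elementary, and stable embeddedness applies.

A definable set is \emph{auxiliary} if it is the image of a definable subset of some $\RV^n$ under a definable map, parameters being allowed. It is \emph{residual} if one can use $\kk^n$ instead. A \emph{family} is a definable map with auxiliary fibers. We need three facts.
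\begin{itemize}
\item[(A1)] An $F$-definable auxiliary set is fixed pointwise by the automorphisms fixing $F^a\cup\RV$. By (Q) and compactness, an $F$-definable map from an affine variety to an auxiliary set is therefore a function of finitely many $\rv(h)$, with $h$ regular over $F^a$. Also, auxiliary subsets of $\VF$ are finite.
\item[(A2)] The codes of uniformly definable subsets of an auxiliary set form an auxiliary set. This is stable embeddedness.
\item[(A3)] An $F$-definable auxiliary set embeds $F^a$-definably in some $\RV^n\times\Gamma^l$.
\end{itemize}
For (A3) it suffices to code a nonempty definable subset $Z\subset(\RV\setminus0)^n$ which is a fiber of an $F^a$-definable map. Definable choice in $\Gamma$ selects a point $\lambda\in\val(Z)$. The set $Z\cap\val^{-1}(\lambda)$ determines $Z$, and it is constructible in a product of one-dimensional $\kk$-vector spaces. It is coded by $\lambda$ and the reduced Gr\"obner bases of the closures of it and of its successive boundaries. Their coefficients lie in $\RV$.

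\subsection{The ring of values}
A \emph{line} is a definable set with a ternary operation, definably isomorphic to $\kk$ with $z_1-z_2+z_3$. Two such isomorphisms differ by $z\mapsto az^q+b$ with $q\in p^{\mathbb Z}$. A \emph{line fibration} over $F$ is a map $X\to S$ with a fiberwise operation, both $F$-definable, whose fibers are lines. Removing a definable section gives a \emph{punctured} line fibration.

Let $\RR(F)$ be the Grothendieck ring of $F$-definable auxiliary sets, with $\LL=[\kk]$, modulo the following relations:
\begin{itemize}
\item[(R1)] $[X]=\LL[S]$ for a line fibration $X\to S$;
\item[(R2)] $[\{(s,\gamma):\alpha(s)<\gamma<\beta(s)\}]=-[S]$ and $[\{(s,\gamma):\alpha(s)<\gamma\}]=0$, for definable $\alpha<\beta:S\to\Gamma$.
\end{itemize}
Since a bounded open interval has class $-1$, every element is the class of a set. A definable set $\Delta\subset\Gamma^m$ has class $\chi'(\Delta)$, where $\chi'$ is the bounded Euler characteristic of \cite[Section 9]{HK}. By cell decomposition, integration against $\chi'$ satisfies Fubini's theorem.

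\begin{lemma}\label{quot}
If a finite group $N$ acts definably on a line fibration $X\to S$, preserving the operation, then $X/N\to S/N$ is a line fibration.
\end{lemma}
\begin{proof}
The fibers are the quotients $X_s/N_s$. Being finite, $N_s$ acts in a coordinate $z$ by maps $z\mapsto az+b$. The invariant polynomials form a polynomial ring, and a generator identifies $X_s/N_s$ with $\kk$. The resulting operation is independent of the choices, hence $F$-definable.
\end{proof}

For a $G$-variety $X$, with the notation of Subsection \ref{conv}, put
$$X^\natural=\big(\{u\in\,]o[\ :\varphi(u)=t\}\times_oX(\kk)\big)/N.$$
This is the $K$-definable residual set obtained from $X$ by Galois twisting.

\begin{proposition}\label{values}
The map $X\mapsto X^\natural$ induces an isomorphism $\KG\cong\RR(K)$.
\end{proposition}
\begin{proof}
Let $\RR^0(K)$ be the Grothendieck ring of $K$-definable residual sets modulo (R1). Over $K^a$, such a set is in definable bijection with a constructible set over $k^a$. Definable maps between constructible sets are piecewise morphisms of their perfections. Comparing the bijection with its Galois conjugates therefore gives, on a stratification, the structure of a $G$-variety. In the same way, the graph of a $K$-definable bijection is piecewise a $G$-variety which maps to both sides by universal homeomorphisms. Torsors under the affine group over a field are trivial. So a line fibration is piecewise $X\times\mathbb A^1\to X$, and the finite Galois group acts by affine maps on the fibers. Thus $\KG=\RR^0(K)$.

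Now let $X$ be auxiliary and $K$-definable. There is a $K$-definable map $\pi:X\to\Gamma^m$ with residual fibers. To get one, embed $X$ by (A3), take the valuations of the nonzero coordinates, and list the values of the conjugates of this map in lexicographic order.

Fix any such $\pi$ and a point $\gamma\in\Gamma^m$. Let $V_\lambda\subset\RV$ be the set of elements of valuation $\lambda$. The valuations of the coordinates take finitely many values on $X_\gamma$. After monomial changes of coordinates over $K^a$, the set $X_\gamma$ is thus a finite disjoint union of subsets of products $\kk^r\times\prod V_{\lambda_i}$, with the $\lambda_i$ linearly independent in $\Gamma/\mathbb Q$. The automorphisms fixing $K^a\cup\kk\cup\Gamma$ act transitively on $\prod V_{\lambda_i}$. So these subsets have the form $Y_j\times\prod V_{\lambda_i}$ with $Y_j$ constructible over $k^a$, and $Y=\bigsqcup Y_j$ is the set of orbits. Hence $G$ acts on $Y$. After stratifying, $Y$ is a $G$-variety with components $Y_j$.

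Suppose $\sigma\in G$ stabilizes $Y_j$, and let $e_i$ be the coordinate in $V_{\lambda_i}$. Then $\sigma(e_i)/e_i$ has values in $\kk^\times$, so it is a function on $Y_j$. It follows that $X_\gamma$ is piecewise an iterated punctured line fibration over $Y^\natural$. By compactness, $\Gamma^m$ has a finite $K$-definable partition such that, over each part $\Delta$, the set $X$ is piecewise an iterated punctured line fibration over some $Y^\natural\times\Delta$, the pieces coming from a stratification of $Y$.

This shows that $\RR^0(K)\to\RR(K)$ is onto. It also shows that $\gamma\mapsto[X_\gamma]\in\RR^0(K)$ is piecewise constant on $\mathbb Q^m$. Put $e(X)=\int[X_\gamma]\,d\chi'$. A second map $\pi'$ takes finitely many values on each fiber of $\pi$. By Fubini's theorem for $\chi'$, both $\pi$ and $\pi'$ give the same value as $(\pi,\pi')$. The map $e$ respects (R1), as one sees by choosing $\pi$ on $S$. It respects (R2), as one sees by adding $\alpha$, $\beta$ and the last coordinate to $\pi$. So $e$ is a left inverse.
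\end{proof}

\subsection{Discs}
Let $A$ be the henselization of $\OO[w]$ at $(\m,w)$, let $\n$ be its maximal ideal, and put $H=A\otimes_\OO\UU$. Elements of $H$ define functions on $\m$. By henselian Weierstrass preparation, every nonzero $h\in H$ has the form
\begin{equation}\label{W}
h=c\,u\prod(w-a_i),\qquad c\in\UU^\times,\quad u\in1+\n,\quad a_i\in\m.
\end{equation}
So the maximal ideals of $H$ correspond to the points of $\m$. If $h$ has no zero, then $\rv(h)$ is constant. If $h$ is not constant, then $h(\m)$ is an open ball. If $h(\m)\subset\OO$, then $h\in A$.

Let $C$ be a smooth curve. Take a smooth $\OO$-curve whose generic fiber is open in $C$. The tube of a closed point of its special fiber is called a \emph{disc} of $C$. An \'etale coordinate identifies it with $\m$, and rational functions without poles on it become elements of $H$. By \eqref{W}, a change of coordinate multiplies $\rv(w(z)-w(z'))$ by a constant in $\kk^\times$. Hence the balls in a disc and their valuative radii are intrinsic. So is the structure of a line on the set of maximal open subballs of a closed ball. Open balls in a disc are discs. A disc which a finite morphism maps into a disc has an open ball as its image.

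Being a disc, a line or an auxiliary set is witnessed by finitely many formulas. So each of these conditions, when it holds for one value of a parameter, holds on a neighborhood. We use this in all compactness arguments below.

A \emph{disc partition} of $C$ is an $F$-definable surjection $\rho:C\to R$ onto an auxiliary set whose fibers, called its \emph{members}, are discs or points.

Let $C$ be smooth and projective, with a finite set of marked points, at least three on each geometric component. It has a unique stable model over $\OO$ \cite{Kn}. Declare two points equivalent if they have the same reduction and, when that reduction is marked or is a node, the same value of $\rv(w_1)$. Here $w_1$ is a local equation of the marked section, or a coordinate in an \'etale local equation $w_1w_2=\varpi$ of the node. The classes are discs, apart from the marked points. They form the \emph{stable partition}, which is $F$-definable when the marked set is. By (A1), adding enough marked points makes a given $F$-definable map to an auxiliary set constant on its members. The partition can be taken equivariant for any finite group acting on $C$.

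We shall also need a uniform description. By \cite[2.24]{dJ}, for each genus and each number $n\geq3$ of marks there is a stable pointed curve $\mathcal C\to\mathcal B$ over a projective $k$-scheme which is finite and surjective over the moduli stack. Let $\mathcal I$ be the product of the ideals of the marked sections and the ideal of the nodal locus, the latter being locally $(w_1,w_2)$. Fix a finite affine cover of $\mathcal C$ and a tuple $g$ of generators of $\mathcal I$ on each chart. For $z\in\mathcal C(\UU)$, let $\tau(z)$ consist of the reduction of $z$ and the vector $g(z)$ modulo $\m\,\mathcal I(z)$, computed in the first chart containing the reduction. Then $\tau$ is a definable map to an auxiliary set. It induces the stable partition on every smooth fiber.

\begin{lemma}\label{cone}
Let $\rho':C\to R'$ and $\rho:C\to R$ be disc partitions, equivariant for a finite group $N$, with $\rho'$ refining $\rho$. For every equivariant map of auxiliary sets $Q\to R$, we have $[(R'\times_RQ)/N]=[Q/N]$ in $\RR(F)$.
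\end{lemma}
\begin{proof}
All balls below lie in discs of $\rho$. Let $\mathcal T$ be the set of closed balls containing a member of $\rho'$, and $\mathcal L$ the set of their maximal open subballs. Let $\mathcal L'$ be the set of open balls, whole discs included, which properly contain a member of $\rho'$. Let $V_\infty$ be the set of members of $\rho'$ which are points in discs of $\rho$. These sets are $F$-definable. They are auxiliary, being images of subsets of $R'\times\Gamma$. We have
\begin{equation}\label{count}
R\sqcup\mathcal L\sqcup V_\infty=R'\sqcup\mathcal L'.
\end{equation}

On one disc, $\rho'$ is a function of finitely many $\rv(w-a_j)$ by (A1). Every ball of $\mathcal T$ in that disc then contains some $a_j$, so these balls form a finite tree. Let $V$ consist of $V_\infty$ and of the leaves and branch points of all these trees. For $\nu\in V$, let $\beta(\nu)\le\infty$ be its radius. Let $\alpha(\nu)$ be the radius of the next larger element of $V$, or $0$ if there is none. Then
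$$\mathcal T\cong\{(\nu,\gamma):\alpha(\nu)<\gamma\le\beta(\nu)\},\qquad
\mathcal L'\cong\{(\nu,\gamma):\alpha(\nu)\le\gamma<\beta(\nu)\}$$
inside $V\times\Gamma$. By (R2), $[\mathcal T]=0$ and $[\mathcal L']=[V_\infty]$. By (R1), $[\mathcal L]=0$. So \eqref{count} gives $[R]=[R']$. The group $N$ preserves radii and line structures. By Lemma \ref{quot}, the same calculation is valid after pulling back to $Q$ and dividing by $N$.
\end{proof}

\subsection{Integration on a curve}
Let $C$ be a smooth projective $F$-curve. A \emph{cover} of $C$ is a finite morphism $C'\to C$ of smooth projective curves, with a finite group $N$ acting over $C$, simply transitively on all but finitely many fibers. It may be inseparable, and $C'$ may be disconnected.

A \emph{presentation} of a family $Y\to C$ consists of a cover, an equivariant disc partition $\rho:C'\to R$, an equivariant map of auxiliary sets $Q\to R$, and an $F$-definable bijection
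$$Y\cong(C'\times_RQ)/N$$
over $C$. We call $Y\to Q/N$ its \emph{contraction}, and put
\begin{equation}\label{int}
\int_CY=[Q/N]\in\RR(F).
\end{equation}

\begin{lemma}\label{exist}
Let $Y\to C$ be a family, $C_1\to C$ a cover, and $\theta$ a definable map from $C_1\times_CY$ to an auxiliary set. There is a presentation such that $C'$ dominates $C_1$, $C'\times_CY=C'\times_RQ$, and $\theta$ factors through $Q$. Finitely many families, with definable maps and operations between them over $C$, can be presented on the same $\rho$ so that these maps and operations descend to the sets $Q$.
\end{lemma}
\begin{proof}
Suppose $c\in C$ is not algebraic over $F$. By (A3), $Y_c$ embeds in some $\RV^n\times\Gamma^l$ over a finite separable extension of $F(c)$. The same formula gives an embedding on a neighborhood of $c$, for a suitable point of the corresponding cover. If $c$ is algebraic, its Galois orbit is a neighborhood over which $Y$ is itself auxiliary.

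Take finitely many of these neighborhoods, and a cover $C'$ dominating $C_1$ and all the covers involved. Collect the formulas, the map $\theta$, and all their translates by $N$ into one tuple, giving a formula a default value where it is undefined. This is an equivariant map $j$ from $C'\times_CY$ to an auxiliary set, injective on each fiber over $C'$. By (A2) we can choose $\rho$ so that the set $j(c',Y_c)$ depends only on $\rho(c')$. Let $Q$ be the image of $(\rho,j)$. For the last assertion, also make the graphs of the maps and operations, transported by $j$, depend only on $\rho(c')$.
\end{proof}

A \emph{motivic function} on a semi-algebraic set $S$ is a function $s\mapsto[Y_s]\in\RR(F(s))$, where $Y\to S$ is a family. If it vanishes at a point, it vanishes on a neighborhood, because only finitely many relations are involved.

\begin{proposition}\label{curve}
\begin{itemize}
\item[(i)] The class \eqref{int} is independent of the presentation. It commutes with extension of the base field and with automorphisms of $\UU$.
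\item[(ii)] If $C_1\to C_2$ is finite and $Y$ is a family over $C_1$, then $\int_{C_1}Y=\int_{C_2}Y$.
\item[(iii)] The integral depends only on the motivic function $c\mapsto[Y_c]$, and is $\RR(F)$-linear in it.
\item[(iv)] For a family over $S\times\VF$, the contractions can be chosen definably in $s\in S$. So its integral over $\VF\subset\mathbb P^1$ is a motivic function on $S$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Take a presentation and a second cover, with group $J$. Let $C''$ be the normalization of the reduced fiber product of the two covers, with group $N\times J$. Let $C''\to R''$ be an equivariant disc partition refining the pullback of $\rho$. The images of its members in $C'$ are discs or points, and $J$ is transitive on the fibers of $C''\to C'$. So $C'\to R''/J$ is a disc partition refining $\rho$. By Lemma \ref{cone}, the presentation given by $R''\times_RQ$ has the same class \eqref{int}.

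We may therefore assume that two presentations $Q_1,Q_2$ have the same $C'$, $N$ and $\rho$. Outside finitely many fibers of $C'\to C$, each $c'$ determines a bijection $Q_{1,\rho(c')}\to Q_{2,\rho(c')}$. Refine $\rho$ so that this bijection depends only on $\rho(c')$ and the exceptional points are members. Then $Q_1\cong Q_2$ equivariantly away from these points. Above them, both $Q_i/N$ are the union of the corresponding fibers of $Y$. This proves independence, and the other claims follow.

(ii) We may assume the curves connected. Choose a presentation over $C_1$, with group $N_1$, such that $C'$ is also a cover of $C_2$ with group $N_2\supset N_1$ and $\rho$ is $N_2$-equivariant. Then $N_2\times^{N_1}Q$ is a presentation over $C_2$ with the same quotient.

(iii) Suppose two families define the same function. By compactness their difference is a finite sum of relations that hold uniformly over definable subsets of $C$: bijections, disjoint unions, (R1) and (R2). By Lemma \ref{exist}, each relation descends to the sets $Q$. By Lemma \ref{quot}, it persists after division by $N$. Linearity is clear.

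(iv) A presentation over $F(s)$ remains one on a neighborhood of $s$. Apply compactness.
\end{proof}

We record some properties of a contraction $Y\to\overline Q=Q/N$. It is surjective, and finite-to-one on each fiber of $Y\to C$. It can be chosen so that a given definable map from $Y$ to an auxiliary set factors through it. Finally, for any auxiliary $Q'\to\overline Q$, over any larger base field, pulling back the presentation gives
\begin{equation}\label{pull}
\int_C Y\times_{\overline Q}Q'=[Q'].
\end{equation}
The last two properties also hold for iterated contractions and iterated integrals.

\subsection{Fubini's theorem}
Let $Y$ be a family over $\VF^2$, with coordinates $x,y$. Write $I_x(Y)$ for the iterated integral with $x$ as the outer variable, and $I_y(Y)$ for the other one. By Proposition \ref{curve}(ii), they agree if $Y$ is supported on a curve. We shall compare them over a generic ball of the $x$-line, and then use compactness.

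A \emph{path} in a variety $Z$ is the image of $\m$ under a $\UU$-morphism $\Spec H\to Z_\UU$. A subset $T$ is \emph{chained} if any two of its points are joined by a finite chain of paths contained in $T$.

\begin{lemma}\label{cells}
Let $Z\to U$ be a finite \'etale Galois cover, with group $N$, of a dense affine open $U\subset\mathbb A_F^2$. Let $\theta$ be a definable map from $Z$ to an auxiliary set. After shrinking $U$, the map $\theta$ factors through an equivariant definable surjection $q:Z\to Q$, with $Q$ auxiliary, such that:
\begin{itemize}
\item[(a)] $I_y((Z\times_QQ')/N)=[Q'/N]$ for every equivariant map of auxiliary sets $Q'\to Q$, over any larger base field;
\item[(b)] the fibers of $q$ are chained.
\end{itemize}
\end{lemma}
\begin{proof}
Shrink $U$ so that the functions given by (A1) for $\theta$ are invertible or zero on each geometric component of $Z$. Shrink it further so that, over a cover $C_1$ of the $y$-line, $Z$ becomes a disjoint union of smooth pullbacks of curves $\mathcal C\to\mathcal B$ with their marked sections removed. The stable partitions of the fibers of $y$ form a family $R$ over the $y$-line, with an action of $N$. The map $\theta$ factors through $R$. The map $\tau$, to which we add the index of the component, factors through the pullback of $R$ to $C_1$.

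Apply Lemma \ref{exist} to $R$, its $N$-action, $\theta$ and $\tau$. Let $C'$ be the resulting cover and $q:Z\to R\to Q$ the composite with the contraction. Two applications of \eqref{int} give (a).

A fiber of $q$ is the image of a set $T'$ of the following kind. There is a member $D$ of the partition of $C'$, and $T'$ consists of the points of the pullback of $Z$ which lie over $D$ and have a given value of $\tau$. Over each point of $D$, the set $T'$ is one disc. So it suffices, when $D$ is a disc, to find a path in $T'$ which is a section over $D$.

The reduction in $\mathcal B$ is constant on $D$, so $D\to\mathcal B$ comes from a morphism $\Spec A\to\mathcal B$. Fix $z_0\in T'$. At its reduction, $\mathcal C_A$ is \'etale locally either smooth with coordinate $w_1$, or given by $w_1w_2=\varpi$. In the first case we take for $w_1$ an equation of the marked section, if there is one. In the second case $\varpi\in A$ has no zero on $D$, so $\varpi\in\varpi(z_0)(1+\n)$. Set $w_1=w_1(z_0)$, and in the second case $w_2=\varpi/w_1(z_0)$. Since $A$ is henselian, this defines a section. The map $\tau$ is constant on it, which proves (b).
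\end{proof}

For the next lemma put $M=F^a$, take $c$ with $\rv(c)\notin\rv(M)$, and let $B=c+c\m$. Let $\mathcal G$ be the group of automorphisms fixing $M\cup\RV$. By (Q) it is transitive on $B$. Let $\mathcal G_c$ be the stabilizer of $c$. For $T\subset Z$ put $T^c=T\cap x^{-1}(c)$. Fix an $F(c)$-definable stable partition $\rho_0$ of the compactification of $Z^c$, with no marked point in $Z^c$.

\begin{lemma}\label{key}
Let $T$ be a chained fiber of $q$ with $x(T)\subset B$, such that $T^c$ meets only finitely many discs of $\rho_0$. Then $T^c$ is a finite disjoint union of points, or of open balls in these discs, permuted transitively by $\mathcal G_c$.
\end{lemma}
\begin{proof}
The group $\mathcal G$ preserves $T$, so every point of $T$ is conjugate to a point of $T^c$.

Suppose first that $T^c$ has no point algebraic over $M(c)$. Then $T$ meets no curve defined over $M$. A regular function on $Z_M$ is thus either zero on $T$ or has no zero there. Since $T$ is chained, its $\rv$ is constant on $T$. By (Q), $T^c$ is one orbit of $\mathcal G_c$. Take an $F(c)$-definable disc partition refining $q$ and $\rho_0$. By (A3), $\mathcal G_c$ has finite orbits on its set of members. This proves the lemma in this case.

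Now suppose that $T^c$ has an algebraic point. Let $E$ be the maximal tamely ramified extension of the henselization of $M(c)$, and $W$ its absolute Galois group. By (Q), elements of $W$ extend to elements of $\mathcal G_c$. The set $T^c$ is $E^a$-definable and $W$-stable. So is the union $\mathcal D$ of the discs of $\rho_0$ that it meets.

\emph{Step 1.} For every $W$-orbit $O\subset\mathcal D(E^a)$ there is a rational function $h_O$ on $Z^c$, defined over $E$ and without poles on $\mathcal D$, such that on each disc $D$ of $\mathcal D$
\begin{equation}\label{hO}
\val h_O=\sum_{o\in O\cap D}n_o\val(w-w(o)),\qquad n_o>0.
\end{equation}
Indeed, marking one more point in each $D$ gives a model in which these discs are tubes of smooth points. Take a generator of the ideal of a section $o\in O$ in the semilocal ring of these points. Multiply its $W$-conjugates, and raise the product to a power of $p$.

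\emph{Step 2.} The set $\val h_O(T^c)$ is a single value or an interval $(\alpha,\infty]$ with $\alpha\geq0$.

Consider a path $\pi:\Spec H\to Z$ in $T$. For $m\in M$, the function $x-m$ has constant $\rv$ on $B$. By \eqref{W}, the map $c\mapsto\pi^*x$ is therefore an $M$-embedding $\iota:M(c)\to H$ with $\iota(e)\in e(1+\n)$ for all $e$. It extends uniquely to $E$ with the same property. For the strict henselization this holds because $A$ is strictly henselian. For a root of order $n$ prime to $p$, put $\iota(e^{1/n})=e^{1/n}(\iota(e)/e)^{1/n}$. In the same way, each $z\in T$ gives a unique $\rv$-preserving $M$-embedding $\iota_z:E\to\UU$ with $\iota_z(c)=x(z)$.

Let $\widetilde h(z)$ be the value at $z$ of $h_O$, with its coefficients transported by $\iota_z$. By (Q), $\iota_z$ extends to some $\sigma\in\mathcal G$. Then $\sigma^{-1}z\in T^c$ and $\widetilde h(z)=\sigma(h_O(\sigma^{-1}z))$. So $\widetilde h$ is defined on all of $T$, and $\val\widetilde h(T)=\val h_O(T^c)$. Along the path, $\widetilde h$ is the pullback of $h_O$ by $(\pi,\iota)$, hence an element of $H$. By \eqref{W}, its valuation on the path is constant or ranges over an interval $(\beta,\infty]$.

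If $\val\widetilde h$ is not constant on $T$, join a given point to one with a different value. The first path on which the valuation varies shows that the given value lies in such an interval. Since $\val h_O(T^c)$ is definable and nonnegative, Step 2 follows.

\emph{Step 3.} Choose $O\subset T^c$. If $\val h_O$ is constant on $T^c$, then $T^c=O$ and we are done. Otherwise its range is $(\alpha,\infty]$, and $T^c$ lies in $\mathcal D'=\{z\in\mathcal D:\val h_O(z)>\alpha\}$. By \eqref{hO}, $\mathcal D'$ is a finite union of open balls, each meeting $O$. So $W$ permutes them transitively.

Suppose $T^c\neq\mathcal D'$. The difference is $E^a$-definable, so it contains a $W$-orbit $O'$ of $E^a$-points. This orbit meets every ball of $\mathcal D'$. The function $\val h_{O'}$ is finite on $T^c$, hence constant by Step 2. On the other hand, $\val h_O$ comes arbitrarily close to $\alpha$ on $T^c$. So in one ball $\{\val(w-w(o))>\beta\}$ of $\mathcal D'$, the set $T^c$ has points where $\val(w-w(o))$ is arbitrarily close to $\beta$. At such points, \eqref{hO} shows that $\val h_{O'}$ is a strictly increasing function of $\val(w-w(o))$. This is a contradiction, so $T^c=\mathcal D'$.
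\end{proof}

Fix a family $Y\to\VF^2$. For a set $B\subset\VF$ defined over $F'\supset F$, put
$$\mu(B)=I_y(Y|_{x\in B})-I_x(Y|_{x\in B})\in\RR(F').$$
Then $\delta(a,s)=\mu(a+s+s\m)\in\RR(F(a,s))$ is a motivic function, and $\delta(a,0)=0$.

\begin{lemma}\label{generic}
If $\rv(s)\notin\rv(F(a)^a)$, then $\delta(a,s)=0$.
\end{lemma}
\begin{proof}
Replace $F$ by $F(a)$ and translate, so that $a=0$. Put $c=s$ and $B=c+c\m$. We may discard curves from $\VF^2$. Argue as in the proof of Lemma \ref{exist}, using curves as neighborhoods of the points that are not Zariski generic. We obtain an \'etale Galois cover $Z\to U$ and an equivariant map $j$ from $Z\times_UY$ to an auxiliary set, injective on fibers. Let $\theta(z)$ be the code of the image of the fiber over $z$.

After shrinking $U$, the stable partitions of the fibers of $x:Z\to\VF$ form a family $R_0$. Let $\rho_0$ be the one at $c$. Let $\theta'$ be the composite of $Z\to R_0$ with a contraction. Each fiber of $\theta'$ meets only finitely many discs of $\rho_0$. Apply Lemma \ref{cells} to $(\theta,\theta',\rv x)$. Then $Y|_U=(Z\times_QQ')/N$ for some $Q'\to Q$. If $Q'_B$ denotes the part of $Q'$ where $\rv x=\rv c$, then
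$$I_y(Y|_{U,\,x\in B})=[Q'_B/N].$$

Lemma \ref{key} applies to every fiber of $q$ over $B$. The points and maximal open balls that it provides form an $N$-equivariant, $F(c)$-definable partition $R^*_c$ of $Z^c$. This is a quotient of any disc partition refining $q$ and $\rho_0$, so it is auxiliary and is a disc partition. The same formula defines a disc partition $R^*_b$ refining $q$ for $b$ in a neighborhood of $c$. That neighborhood contains $B$, since $\mathcal G$ is transitive on $B$. By \eqref{int}, the inner integral of $Y|_U$ at $x=b$ is the class of
$$Y^*_b=(R^*_b\times_QQ')/N.$$

Choose an $F$-definable contraction $Y^*\to Q''$ through which $Y^*\to Q'/N$ factors. By Lemma \ref{key}, each fiber of $Y^*\to Q'/N$ over $Q'_B/N$ is one orbit of $\mathcal G$. By (A1), the contraction is constant on these orbits. So $Q''\to Q'/N$ is bijective over $Q'_B/N$. Now \eqref{pull} gives $I_x(Y|_{U,\,x\in B})=[Q'_B/N]$.
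\end{proof}

\begin{proposition}\label{fubini}
For every family $Y\to\VF^2$ we have $I_x(Y)=I_y(Y)$.
\end{proposition}
\begin{proof}
Let $B$ be a definable union of members of a disc partition $\rho:\VF\to R$, and let $B_u$ be the member containing $u$. Then
\begin{equation}\label{average}
\mu(B)=\int_{u\in B}\mu(B_u)\,du.
\end{equation}
To see this, take for either order of integration an iterated contraction $Y|_{x\in B}\to Q$ through which $\rho(x)$ factors. By \eqref{pull}, the integral over $B_u$ is $[Q_{\rho(u)}]$. By \eqref{int}, this function of $u$ has integral $[Q]$.

In particular, let $B$ be an open ball defined over $F'$ and containing a point $a\in F'$. The partition by $\rv(u-a)$ gives
\begin{equation}\label{ball}
\mu(B)=\int_{a+s\in B}\delta(a,s)\,ds\quad\text{in }\RR(F').
\end{equation}

Put $\Lambda(a)=\{\val s:\delta(a,s)\neq0\}$. The set of $s$ with $\delta(a,s)\ne0$ is an intersection of $F(a)$-definable sets. By Lemma \ref{generic} and compactness, it lies in finitely many fibers of $\rv$. So $\Lambda(a)$ is finite.

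Let $B$ be an open ball disjoint from $F^a$. By (Q), its points are conjugate over $F^a\cup\RV$, so $\Lambda(a)$ is the same for all $a\in B$. Suppose $\delta(a,s)\ne0$ with $a,a+s\in B$, and take $\val s$ maximal. Since $\Lambda(a+s)=\Lambda(a)$, formula \eqref{ball} gives
$$\delta(a,s)=\int_{\val s'>\val s}\delta(a+s,s')\,ds'=0,$$
a contradiction. Thus the integrand of \eqref{ball} vanishes for such a ball $B$.

It follows that $\delta(a,s)=0$ whenever $a+s+s\m$ is disjoint from $F^a$. By compactness, there is a nonempty finite $F$-definable set $P\subset F^a$ such that $\delta(a,s)=0$ whenever $a+s+s\m$ is disjoint from $P$. Partition $\VF$ by $(\rv(u-b))_{b\in P}$. The members are the points of $P$ and open balls disjoint from $P$. By \eqref{ball}, $\mu(B_u)=0$ in $\RR(F(u))$ for every $u$. By \eqref{average}, $\mu(\VF)=0$.
\end{proof}

\subsection{The volume}
Let $Y$ be an $F$-definable set which admits an $F$-definable map $x:Y\to\VF^n$ with auxiliary fibers. Every semi-algebraic set does. Put
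$$\Vol(Y)=\int dx_1\cdots\int dx_n\,[Y_x]\in\RR(F).$$

\begin{theorem}\label{vol}
The class $\Vol(Y)$ is independent of $x$. It is additive, multiplicative and invariant under definable bijections. It commutes with extension of the base field and with automorphisms of $\UU$. Moreover:
\begin{itemize}
\item[(i)] $\Vol(Y)=\int\Vol(h^{-1}(a))\,da$ for every definable $h:Y\to\VF$;
\item[(ii)] $\Vol(Y)=\int_CY$ for a family over a curve $C$;
\item[(iii)] if $\rho_i:\VF\to R_i$ are disc partitions and $Q\to\prod R_i$ is a map of auxiliary sets, then $\Vol(\VF^n\times_{\prod R_i}Q)=[Q]$.
\end{itemize}
\end{theorem}
\begin{proof}
By Propositions \ref{curve} and \ref{fubini}, two adjacent integrations can be exchanged. Appending a further function $h$ as the last coordinate changes nothing, since $h$ has finite image on each $Y_x$ by (A1). So two maps $x$ and $x'$ give the same value as $(x,x')$. Putting $h$ first gives (i). The other assertions follow from Proposition \ref{curve} and \eqref{int}, one variable at a time.
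\end{proof}

For $F=K$ we regard $\Vol(Y)$ as an element of $\KG$, by Proposition \ref{values}.

\section{Proof of the theorem for regular functions}\label{secreg}
\subsection{Convolution as an integral}
All points of $\m^*=\m\setminus\{0\}$ are conjugate over $k$. For $\alpha\in\RR(K)$ and $a\in\m^*$, substituting $a$ for $t$ gives a class $\alpha(a)\in\RR(k(a))$. This defines a motivic function on $\m^*$. If $h:T\to\m$ is $k$-definable and $\alpha=\Vol(h^{-1}(t))$, then $\Vol(h^{-1}(a))=\alpha(a)$.

\begin{lemma}\label{zero}
For every $\alpha$ we have $\int_{\m^*}\alpha(a)\,da=0$. For every rational point $\x$ of a $k$-variety, $\Vol(]\x[)=1$.
\end{lemma}
\begin{proof}
By Proposition \ref{values} we may take $\alpha=[X]$ for a $G$-variety $X$. In the notation of Subsection \ref{conv}, the function $\alpha(a)$ comes from the family
\begin{equation}\label{family}
\big((]o[\ \setminus\ o)\times_oX(\kk)\big)/N\longrightarrow\m^*.
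\end{equation}
Partition the punctured tube by the $\rv$ of a local parameter. The set of members is a punctured line fibration over $o\times(0,\infty)$. By \eqref{int} and Lemma \ref{quot}, the volume is $(\LL-1)[X(\kk)/N]\,[(0,\infty)]=0$.

For the second claim, embed the variety locally in affine space with $\x$ as the origin. The punctured tube is the disjoint union of the sets $\{z_1=\dots=z_{i-1}=0\neq z_i\}$. Each has volume zero, by the first claim and Theorem \ref{vol}(i) with $h=z_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
We claim that
\begin{equation}\label{star}
\alpha*\beta=-\int_{\m\setminus\{0,t\}}\alpha(a)\,\beta(t-a)\,da.
\end{equation}
Take $\alpha=[X]$ and $\beta=[Y]$. Let $\Phi$ be the part of the curve $\varphi(u_1)+\varphi(u_2)=t$ on which both $u_i$ lie in the punctured tube of $o$. By \eqref{family}, the integral is the volume of $\Phi\times^{N\times N}(X\times Y)(\kk)$.

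The chosen semistable model defines a disc partition of $\Phi$, just as a stable model does. Its set of members has three parts. The first is $\mathsf F^\natural$. The second is a punctured line fibration over a bounded open interval for each node. The third is a punctured line fibration over $(0,\infty)$ for each removed point. By \eqref{int} and Lemma \ref{quot}, the integral equals
$$[\mathsf F\times^{N\times N}(X\times Y)]-(\LL-1)[\mathsf N\times^{N\times N}(X\times Y)].$$
This proves \eqref{star}. Hence $*$ is well defined, bilinear and commutative. By Lemma \ref{zero}, $\alpha*1=-(0-\alpha(t))=\alpha$.

Next, $(\alpha*\beta)*\gamma$ is the integral of $\alpha(a_1)\beta(a_2)\gamma(a_3)$ over the triples in $(\m^*)^3$ with sum $t$ and $a_1+a_2\neq0$. The omitted locus contributes $\gamma\int_{\m^*}\alpha(a)\beta(-a)\,da$, which vanishes by Lemma \ref{zero}. So the expression is symmetric in $\alpha,\beta,\gamma$, and $*$ is associative.

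In the tame case the curve is $u_1^m+u_2^m=s^m$ with $s^m=t$. Blowing up $u_1=u_2=s=0$ gives a suitable model above the origin, with $\mathsf F=\mathsf F_1^m$ and $\mathsf N=\{\zeta:\zeta^m=-1\}$. Since $\mathsf F_0^m\to\mathsf N$ is a punctured line fibration, \eqref{wild} becomes \eqref{tame}.
\end{proof}

\subsection{Decomposition of the analytic Milnor fiber}
\begin{lemma}\label{sum}
Let $T$ be a $k$-definable semi-algebraic set, and let $f_1,f_2:T\to\m$ be $k$-definable. Put $\alpha_i=\Vol\{f_i=t\}$. Assume that
$$\Vol\{f_1=a,\ f_2=b\}=\alpha_1(a)\alpha_2(b)\qquad\text{for all }a,b\in\m^*.$$
Then $1-\Vol\{f_1+f_2=t\}=(1-\alpha_1)*(1-\alpha_2)$.
\end{lemma}
\begin{proof}
By Theorem \ref{vol}(i) and \eqref{star}, the part of $\{f_1+f_2=t\}$ where $f_1f_2\neq0$ has volume $-\alpha_1*\alpha_2$. By Lemma \ref{zero}, the part where $f_1=0$ has volume
$$\Vol\{f_2=t\}-\int_{\m^*}\alpha_1(a)\,\alpha_2\,da=\alpha_2.$$
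Likewise the part where $f_2=0$ has volume $\alpha_1$. The total is $\alpha_1+\alpha_2-\alpha_1*\alpha_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
Apply Lemma \ref{sum} to $f$ and $g$ on $T=\ ]\x[\,\times\,]\y[$. Both tubes have volume $1$, and the volume is multiplicative. So $\alpha_1=\Sc_{f,\x}$, $\alpha_2=\Sc_{g,\y}$, and the hypothesis holds.
\end{proof}

\begin{remark}
Return to $p=2$ and $f=x^2+x^3$, with $k$ algebraically closed. Now $\Sc_f$ is the class of two points exchanged by wild inertia. The plane cubic $f(x)+f(y)=t$ is smooth and supersingular. So it acquires good reduction $\mathcal E$ over a finite extension, and its volume is the class of the $G$-variety $\mathcal E$. At $t=0$ the cubic is a line and a conic, tangent at the origin, and its smooth locus has class $2\LL$. Thus $\Sc_{f\oplus f}=[\mathcal E]-2\LL$, and the theorem reads
$$(1-\Sc_f)*(1-\Sc_f)=1+2\LL-[\mathcal E].$$
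\end{remark}

\subsection{Comparison with the resolution formula}
Let $f_1,\dots,f_l$ be regular functions on a smooth variety, vanishing at $\x$. Let $h$ be a resolution of $f_1\cdots f_l$ on a neighborhood of $\x$, such that the divisors of the $f_j\circ h$ have no common component. Cut $h^{-1}(\x)$ into locally closed pieces $S$. We require each piece to lie in one stratum $E_I^\circ$ and in a chart where $f_j\circ h=u_j\prod_{i\in I_j}y_i^{n_i}$, with $u_j$ a unit and $I=\bigsqcup I_j$. For $a\in(\m^*)^l$ put
$$Q_h(a)=\bigsqcup_S\Big\{(e,r)\in S(\kk)\times\rv(\m^*)^I:\ u_j(e)\prod_{i\in I_j}r_i^{n_i}=\rv(a_j)\text{ for all }j\Big\}.$$

\begin{proposition}\label{snc}
Assume that each $\gcd_{i\in I_j}n_i$ is prime to $p$. Then
$$\Vol\{z\in\,]\x[\ :f_j(z)=a_j\text{ for all }j\}=[Q_h(a)].$$
For $l=1$, the class $[Q_h(t)]$ is the right side of \eqref{res}.
\end{proposition}
\begin{proof}
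The set in question lifts bijectively along $h$. After cutting $S$ further, complete the $y_i$ to \'etale coordinates $(y,z)$. A point reducing to $e\in S(\kk)$ is then given by any $y\in\m^I$ and any $z$ with residue $z(e)$.

In each $I_j$ choose an index with $n_i$ prime to $p$. Fix a point $(e,r)$ of $Q_h(a)$, and values of the other coordinates in the balls that it prescribes. By Hensel's lemma, the equations have exactly one solution in the chosen coordinates with $\rv(y_i)=r_i$. So Theorem \ref{vol}(iii) gives the first claim.

Let $l=1$. Make a monomial change of coordinates with first coordinate $\prod r_i^{n_i/m_I}$. The part of $Q_h(t)$ over $S$ becomes $(\widetilde E_I^\circ|_S)^\natural\times\val^{-1}(\Delta)$, where $\Delta$ is a bounded open simplex of dimension $|I|-1$ and the preimage is taken in $\RV^{|I|-1}$. The second factor has class $(1-\LL)^{|I|-1}$.
\end{proof}

\section{Proof of Theorem \ref{formal}}\label{secformal}
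Write $k\langle x\rangle$ for the ring of algebraic power series. We use Artin's theorem \cite[Theorem 1.10]{Ar}: a solution in $k[[x]]$ of a finite polynomial system over $k\langle x\rangle$ can be approximated to any order by a solution in $k\langle x\rangle$.

\subsection{Algebraizable functions}
Suppose two algebraic power series differ by a formal change of coordinates. By Artin's theorem they differ by an algebraic one. The latter is a $k$-definable bijection of $\m^d$, so the two series have the same class \eqref{def}. Thus $\Sc_f$ is well defined for algebraizable $f$. In characteristic zero it agrees with \eqref{res}, by Proposition \ref{snc}.

If $f$ and $g$ are algebraizable, so is $f\oplus g$. Since $\Sc_f^\phi=(-1)^d(1-\Sc_f)$, Theorem \ref{formal} follows in this case from Theorem \ref{regular}.

\subsection{Arbitrary formal functions in characteristic zero}
We approximate the functions together with their resolutions. This use of approximation is in the spirit of \cite[Expos\'e III]{ILO}. The definition of $Q_h(a)$ makes sense for resolutions over $k[[z]]$, where $z=(z_1,\dots,z_d)$.

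\begin{lemma}\label{approx}
Consider finitely many elements of $k[[z]]$, polynomial relations between them, and resolutions of some of them, with finitely many charts as above. There are data of the same kind over $k\langle z\rangle$ which satisfy the same relations and have the same reduction modulo $(z)^2$. In particular they give the same sets $Q_h(a)$.
\end{lemma}
\begin{proof}
Embed each resolution $Y$ in some $\mathbb P^n_{k[[z]]}$. Being regular, it is locally defined by $n$ equations. We keep track of these equations, the divisors $E_i$ with their local equations $y_i$, the monomial expressions of the functions, and the fact that $h$ is an isomorphism where the resolved function is nonzero. All this descends to a finitely generated $k\langle z\rangle$-subalgebra of $k[[z]]$. By Artin's theorem, this subalgebra has a $k\langle z\rangle$-homomorphism to $k\langle z\rangle$ congruent to the inclusion modulo $(z)^2$. Let $Y'$ be the base change.

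The closed points of $Y'$ are those of $Y$, with the same cotangent spaces, of dimension $d$. Since $Y'$ is locally defined by $n$ equations, it has dimension at least $d$ at these points. So $Y'$ is regular. The $y_i$ have the same classes in the cotangent spaces as before, so the divisors still have strict normal crossings. The closed fiber, its strata and the restrictions of the units are unchanged. These determine $Q_h(a)$.
\end{proof}

Apply the lemma to two resolutions of $f$. By Proposition \ref{snc}, both give for \eqref{res} the volume of the Milnor fiber of one algebraic series. So $\Sc_f\in\KG$ is independent of the resolution.

Now let $h_1$ and $h_2$ be resolutions of $f$ and $g$. Over $k[[x,y]]$ we consider four resolutions. The first two are the pullbacks of $h_1$ and $h_2$, which resolve $f$ and $g$. The third is their fiber product, which resolves $fg$; on it the divisors of $f$ and $g$ have no common component. The fourth is any resolution of $f+g$. The sets attached to the first three are $Q_{h_1}(a)$, $Q_{h_2}(b)$ and $Q_{h_1}(a)\times Q_{h_2}(b)$.

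Apply Lemma \ref{approx} to all four at once, and let $f',g'\in k\langle x,y\rangle$ be the approximations of $f$ and $g$. Their variables need not be separated. Nevertheless, on the tube of the origin Proposition \ref{snc} gives
$$\Vol\{f'=t\}=\Sc_f,\qquad\Vol\{g'=t\}=\Sc_g,\qquad\Vol\{f'+g'=t\}=\Sc_{f\oplus g},$$
$$\Vol\{f'=a,\ g'=b\}=\Sc_f(a)\,\Sc_g(b)\qquad(a,b\in\m^*).$$
So Lemma \ref{sum} applies, and $1-\Sc_{f\oplus g}=(1-\Sc_f)*(1-\Sc_g)$. Multiplying by the signs completes the proof of Theorem \ref{formal}.\qed

\end{document}
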